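\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Si}{\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\dd}{\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\slope}{|\nabla E|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
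\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Lip}{Lip}

\title{\sc Infinitely many free boundary minimal surfaces in any codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every simply connected closed submanifold $N\hookrightarrow\R^n$ of dimension at least two supports infinitely many (branched) free boundary minimal surfaces of genus zero, with pairwise different and uniformly bounded areas. No symmetry, convexity or genericity is assumed, and the codimension is arbitrary. The same holds with bounded genus whenever $N$ contains an incompressible surface, so in particular for every closed orientable surface in $\R^n$. The proof deforms a map and a domain metric simultaneously, as does the flow of Rupflin, Struwe and Wright. We apply this deformation to all ways of cutting many holes into a closed surface, and show that the resulting critical values accumulate.
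\end{abstract}

\maketitle

\section{Introduction}
\subsection{Free boundary minimal surfaces}
Let $N\hookrightarrow\R^n$ be a smooth closed submanifold. By a \emph{free boundary minimal surface supported by $N$} we mean a non-constant smooth map $X$ from a compact, connected, oriented Riemannian surface with non-empty boundary into $\R^n$ which is harmonic and weakly conformal, sends the boundary into $N$, and has normal derivative orthogonal to $N$. As in \cite{DP,RSW}, branch points are allowed and the interior of the surface may cross $N$. The basic question is how many such surfaces a given $N$ supports.

For general $N$, what is known concerns discs. After Courant's work on minimisers \cite{Co}, a min-max disc was found by Struwe \cite{St1} for embedded spheres in $\R^3$ and by Fraser \cite{Fr} in all dimensions and codimensions; see also \cite{LP,LSZ}. Pigati \cite{Pi} developed a min-max theory for domains of any topological type. Its solutions can however lose topology or be multiply covered, so that a more complicated domain need not lead to a new surface.

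Much more is known in two special situations. For surfaces $N\subset\R^3$, the theory of minimal hypersurfaces applies. Wang \cite{Wa} obtained infinitely many solutions in this way, without a bound on their genus or area, and embedded discs and annuli in convex bodies are constructed in \cite{GJ,MNS,SSWZ}. For round spheres and ellipsoids, free boundary minimal surfaces arise from extremal Steklov eigenvalues, see Fraser--Schoen \cite{FS} and \cite{KKMS,Pe}. Neither method is available for a general support in $\R^n$, $n\ge4$, and to our knowledge no theorem provides more than a disc in that setting.

\subsection{Deformation of maps and metrics}
Free boundary minimal surfaces are the critical points of the Dirichlet energy $E(u,g)$, viewed as a function of both the map and the domain metric. Building on the Plateau flow \cite{St2}, Rupflin, Struwe and Wright \cite{RSW} recently introduced a gradient flow of the pair $(u,g)$ in order to produce such surfaces from domains of arbitrary topological type. They show that it subconverges to a critical point if the metric does not degenerate and the energy does not concentrate.

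To obtain new surfaces from such a deformation one has to allow for both of these phenomena, and one has to show that the limits are not always made up of the same few surfaces. We address the first point by measuring the speed of the metric in $L^\infty$ rather than in $L^2$. This gives a pseudo-gradient flow which exists for all time and moves the conformal structure only a bounded Teichm\"uller distance in bounded time. We then prove an energy identity for the corresponding Palais--Smale sequences that allows arbitrary degeneration and concentration. We address the second point by showing that the critical values accumulate.

\subsection{Main results}
We denote by $\cA_\gamma\subset[0,\infty)$ the closure of the set of all finite sums of areas of free boundary minimal surfaces of genus at most $\gamma$ supported by $N$. Repeated summands and the empty sum are allowed.

\begin{thm}\label{thm:1}
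Let $N\hookrightarrow\R^n$ be a simply connected closed submanifold of dimension at least two. More generally, let $N$ be a closed submanifold which admits a smooth map $f\colon S^m\to N$, $m\geq2$, with $f_*[S^m]\ne0$ in $H_m(N;\Z)$. Then there is a number $0<W\le4\pi\Lip(f)^2$ so that
\[
\cA_0\cap(W-\de,W)\neq\emptyset\quad\text{for every }\de>0.
\]
In particular, $N$ supports infinitely many free boundary minimal surfaces of genus zero whose areas are pairwise different and less than $W$.
\end{thm}

For simply connected $N$ the map $f$ is provided by the Hurewicz theorem. The last claim follows from the first, since finitely many positive numbers have only finitely many sums below $W$. For the same reason, these surfaces cannot all be branched covers of finitely many surfaces.

A map from a closed surface into $N$ is \emph{incompressible} if it sends every non-contractible simple closed curve to a non-contractible loop.

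\begin{thm}\label{thm:2}
Let $S$ be a closed oriented surface of genus $\gamma\ge1$ and let $f\colon S\to N$ be incompressible. Let $W$ be the infimum of $E(U,g)$ over all metrics $g$ on $S$ and all smooth maps $U\colon S\to N$ that induce the same homomorphism on $\pi_1$ as $f$, up to conjugation. Then $W>0$ and
\[
\cA_\gamma\cap(W-\de,W)\neq\emptyset\quad\text{for every }\de>0.
\]
In particular, $N$ supports infinitely many free boundary minimal surfaces of genus at most $\gamma$ whose areas are pairwise different and less than $W$.
\end{thm}

\begin{cor}\label{cor:1}
Each of the following supports infinitely many free boundary minimal surfaces of bounded genus and with bounded, pairwise different areas, however it is embedded in $\R^n$: a closed manifold with $H_2(N;\Z)\ne0$; a closed surface other than $\R P^2$; a closed orientable prime $3$-manifold.
\end{cor}

\begin{rmk}
The results fail in dimension one, as every solution supported by a round circle is a branched cover of a disc. We do not know whether every closed $N$ of dimension at least two supports infinitely many solutions. We also make no claim on embeddedness or on the number of boundary components of the surfaces we obtain.
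\end{rmk}

The model for the proof is the first Steklov eigenvalue of planar domains, which corresponds to $N=S^2$. Fraser and Schoen \cite{FS} maximise this eigenvalue over domains with $b$ boundary components. The associated areas lie below $4\pi$ by \cite{Ko} and tend to $4\pi$ by the homogenisation result of Girouard and Lagac\'e \cite{GL}; see also Karpukhin--Stern \cite{KS2}. We show that this pattern persists when there is no eigenvalue to maximise, using a degree argument on Teichm\"uller space in place of the maximisation. Our definition of $W$ in Theorem \ref{thm:1} follows the idea of the relaxed min-max energy of \cite{KS1}, and Theorem \ref{thm:2} starts from the minimisation problem of Schoen and Yau \cite{SY}.

\medskip
\textbf{Outline of the paper.} Section \ref{sect:main} states the two analytic results on which the proofs rest, an energy identity and a deformation theorem. They are proven in Sections \ref{sect:PS} and \ref{sect:flow}, using area estimates from the appendix. In Section \ref{sect:holes} we apply the deformation to perforated surfaces, and in Section \ref{sect:proofs} we complete the proofs of the main results.

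\section{Almost critical sequences and deformations}\label{sect:main}
\subsection{Set-up}
We write $d(y)=\dist(y,N)$ and fix $R\ge1$ with $N\subset B_R(0)$. We also fix $F\in C^\infty(\R^n)$ which equals $\frac12d^2$ near $N$ and is constant outside a compact set, and we set $P_y=\mathrm{Id}-D^2F(y)$. For $y\in N$ we have $\nabla F(y)=0$, and $P_y$ is the orthogonal projection onto $T_yN$. All constants may depend on $N$.

Let $\Si$ be a compact connected oriented surface of genus $\gamma$ with $b\ge3$ boundary components. Let $\cP(\Si)$ be the set of pairs $(u,g)$ of a map $u\in C^0\cap H^1(\Si;\R^n)$ and a continuous metric $g$. This is an open subset of a Banach space. The energy $E(u,g)=\frac12\int_\Si|\dd u|_g^2$ has first variation
\begin{equation}\label{eq:var}
\dd E(u,g)[v,h]=\int_\Si\ip{\dd u}{\dd v}-\frac12\int_\Si\ip{h}{k(u,g)},\qquad k(u,g)=u^*g_{\R^n}-\tfrac12|\dd u|_g^2\,g.
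\end{equation}

It will be important not to require that all of $\partial\Si$ is mapped into $N$. We only constrain $u$ on its \emph{contact set}
\[
Z(u)=\{x\in\partial\Si:u(x)\in N\}.
\]
A variation $v$ is \emph{admissible} for $u$ if $v=P_u\varphi+\psi$, where $\varphi,\psi\in C^0\cap H^1(\Si;\R^n)$ and $\psi$ vanishes near $Z(u)$. With $\norm v_g=\norm v_{L^\infty}+\norm{\dd v}_{L^2(\Si,g)}$ we define the slope
\[
\slope(u,g)=\sup\Big\{\int_\Si\ip{\dd u}{\dd v}:v\text{ admissible},\ \norm v_g\le1\Big\}+\frac12\norm{k(u,g)}_{L^1(\Si,g)}.
\]
To measure the energy that lies away from $N$, we fix a smooth non-decreasing function $\zeta$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$ and set
\[
G_\eta(u,g)=\int_\Si\zeta\big(d(u)/\eta\big)|\dd u|_g^2,\qquad\eta>0.
\]
All these quantities are conformally invariant. We use $E$ and $G_\eta$ on closed surfaces as well.

\subsection{The energy identity}
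In Section \ref{sect:PS} we prove the following result, which makes no assumption on the conformal structures or on the contact sets.

\begin{prop}\label{prop:PS}
Let $(u_j,g_j)\in\cP(\Si)$ satisfy $\slope(u_j,g_j)\to0$ and $E(u_j,g_j)\to e<\infty$. Then $e\in\cA_\gamma$. If $e>0$, then $\limsup_j G_\eta(u_j,g_j)>0$ for some $\eta>0$.
\end{prop}

Palais--Smale sequences for a fixed metric can lose energy on necks, see \cite{Pa}. Here this is prevented by the second term of the slope, which makes the energy asymptotically equal to the area.

\subsection{The deformation}
A gap in $\cA_\gamma$ below $W$ allows us to push the energy down across this gap. We can even start slightly above $W$, whether or not $W$ is itself a critical value, provided the map is close to $N$.

\begin{prop}\label{prop:flow}
Let $0<2\de<W$ and suppose that
\begin{equation}\label{ass:gap}
\cA_\gamma\cap(W-2\de,W)=\emptyset.
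\end{equation}
Then there is $\eta>0$, and for every sufficiently small $\beta\in(0,\frac12)$ there are $T>0$ and a continuous deformation $(u,g)\mapsto(u_t,g_t)$, $t\in[0,T]$, of $\cP(\Si)$ that starts at the identity and has the following properties.
\begin{enumerate}
\item The energy does not increase, pairs of zero energy do not move, and $Z(u)\subset Z(u_t)$.
\item We have $e^{-T}g\le g_t\le e^Tg$. For $(u,g)$ in a compact set, all $g_t-g$ lie in a finite dimensional space of smooth tensors with compact support in the interior of $\Si$.
\item We have $E(u_T,g_T)\le W-\de$ whenever
\begin{equation}\label{ass:start}
E(u,g)\le W+\beta,\quad\text{and either}\quad E(u,g)\le W-\beta\quad\text{or}\quad G_\eta(u,g)\le\eta/2.
\end{equation}
\end{enumerate}
The numbers $\eta$ and $T$, and the allowed range of $\beta$, depend on $\Si$ only through $\gamma$ and $b$.
\end{prop}

The point is that $\de$ does not depend on $b$, even though $\eta$, $\beta$ and $T$ do. We will cut $b$ holes into an almost optimal family of closed surfaces in all possible ways and deform the result. For some choices the holes end up small and densely distributed, and we can then fill them in at a cost that tends to zero as $b\to\infty$. This will produce closed surfaces with energy less than $W-\de/2$ and contradict the definition of $W$.

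\section{Analysis of almost critical sequences}\label{sect:PS}
Let $(u_j,g_j)$ be as in Proposition \ref{prop:PS}. Since $E$, $G_\eta$ and $\slope$ depend continuously on $g$, we can assume that the metrics are smooth. In this section $C$ may depend on an upper bound for the energies, and we pass to subsequences freely.

\subsection{Control of the Laplacian}
\begin{lemma}\label{lemma:measure}
There are $\tilde u_j\in H^1(\Si;\R^n)$ and $\R^n$-valued measures $\mu_j$ on $\Si$ with $|\mu_j|(\Si)\le C$ and $\norm{\dd(u_j-\tilde u_j)}_{L^2}\to0$ so that $\int\ip{\dd\tilde u_j}{\dd\varphi}=\int\varphi\,\dd\mu_j$ for all $\varphi\in C^\infty(\Si;\R^n)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:measure}]
We drop the index and write $\sigma=\slope(u,g)\le1$ and $Z=Z(u)$. We claim that
\begin{equation}\label{est:force}
\Big|\int\ip{\dd u}{\dd\varphi}\Big|\le C\norm\varphi_{L^\infty}+C\sigma\norm{\dd\varphi}_{L^2}.
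\end{equation}
To see this we split $\dd u=P_u\dd u+\dd(\nabla F(u))$. As $P_u$ is symmetric, $\int\ip{P_u\dd u}{\dd\varphi}$ differs from $\int\ip{\dd u}{\dd(P_u\varphi)}$ by at most $C\norm\varphi_{L^\infty}$. Since $P_u\varphi$ is admissible, this part satisfies \eqref{est:force}.

For the second part, let $H_Z$ be the $H^1$-closure of the continuous $H^1$-maps that vanish near $Z$. The map $\nabla F(u)$ is continuous and vanishes on $Z$, so lies in $H_Z$. Let $\varphi-\psi$ minimise the energy in $\varphi+H_Z$. By truncation we can choose it so that $\norm\psi_{L^\infty}\le2\norm\varphi_{L^\infty}$. By minimality, $\norm{\dd\psi}_{L^2}\le\norm{\dd\varphi}_{L^2}$ and
\[
\int\ip{\dd(\nabla F(u))}{\dd\varphi}=\int\ip{\dd(\nabla F(u))}{\dd\psi}.
\]
We approximate $\psi$ in $H^1$ by continuous maps $\psi'$ with the same $L^\infty$-bound that vanish near $Z$. Then $\int\ip{\dd(\nabla F(u))}{\dd\psi'}$ differs from $\int\ip{\dd u}{\dd(D^2F(u)\psi')}$ by at most $C\norm\varphi_{L^\infty}$, and $D^2F(u)\psi'$ is admissible. This proves \eqref{est:force}.

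By the Hahn--Banach theorem we can now write $\int\ip{\dd u}{\dd\varphi}=\int\varphi\,\dd\mu+\int\ip{\omega}{\dd\varphi}$, where $|\mu|(\Si)\le C$ and $\norm\omega_{L^2}\le C\sigma$. We define $\tilde u$ by letting $\dd(u-\tilde u)$ be the $L^2$-projection of $\omega$ onto the exact forms.
\end{proof}

From now on we extend $u_j$ and $\tilde u_j$ evenly to the Schottky double $\hat\Si_j$ of $(\Si,g_j)$ and write $\mu_j=-\Delta\tilde u_j$ there. These measures have bounded mass. They belong to $H^{-1}$, so have no atoms. In conformal coordinates the area density $J(u)=|\partial_1u\wedge\partial_2u|$ satisfies
\begin{equation}\label{est:conformal}
0\le\tfrac12|\nabla u|^2-J(u)\le C|k(u)|,
\end{equation}
and $k(\tilde u_j)\to0$ in $L^1$.

\subsection{Decomposition of the domain}
We fix $\eps\in(0,1)$ and add marked points which record where $|\mu_j|$ concentrates. Call a closed ball for the hyperbolic metric of $\hat\Si_j$ \emph{small} if its radius is at most a tenth of the injectivity radius at its centre. We successively select disjoint small balls of $|\mu_j|$-measure at least $\eps$, each time with radius at most twice the infimum of the radii still available. This stops after at most $C/\eps$ steps. We mark two points off $\partial\Si$ in each selected ball, together with their mirror images.

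Every small ball $B$ of measure at least $\eps$ meets a selected ball of at most twice its radius, so $5B$ contains two marked points. By Koebe's distortion theorem there is hence a universal $c>0$ with the following property:
\begin{equation}\label{est:marked}
\parbox{0.8\textwidth}{if the image of a conformal embedding $\phi\colon D_1\to\hat\Si_j$ of the unit disc contains at most one marked point, then $|\mu_j|(\phi(D_c))<\eps$.}
\end{equation}

We now apply the Deligne--Mumford compactness theorem \cite{Hum} to these symmetric marked surfaces. It gives a closed, possibly disconnected, Riemann surface $\hat\Si_\infty$ with a finite set of nodal points, whose complement we denote by $\hat\Si_\infty^*$. It also gives a fixed number of disjoint conformal cylinders $[0,L_j]\times S^1\subset\hat\Si_j$ without marked points, where $L_j\to\infty$. For each $\ell$, the complements of the middle parts $[\ell,L_j-\ell]\times S^1$ converge smoothly to a compact set $K_\ell$, and these sets exhaust $\hat\Si^*_\infty$. The marked points converge to distinct points of $\hat\Si^*_\infty$.

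The convergence respects the reflections, so $\hat\Si_\infty$ is the double of a compact oriented surface $\Si_\infty$. The components of $\Si_\infty$ have genus at most $\gamma$, and some may be closed.

Let $\nu$ be the weak limit of $|\mu_j|$ on $\hat\Si^*_\infty$. From \eqref{est:marked}, after shortening the cylinders slightly, we get
\begin{equation}\label{est:atoms}
\nu(\{x\})\le\eps\ \text{ for all }x,\qquad|\mu_j|([i,i+1]\times S^1)\le C\eps\ \text{ on all cylinders}.
\end{equation}
We apply Lemma \ref{lemma:neck} on each cylinder and sum with the Cauchy--Schwarz inequality. The squares of the masses in \eqref{est:atoms} add up to at most $C\eps$. Combined with \eqref{est:conformal} this gives
\begin{equation}\label{est:necks}
\limsup_{\ell\to\infty}\limsup_{j\to\infty}\sum_{\text{cylinders}}E\big(\tilde u_j;[\ell,L_j-\ell]\times S^1\big)\le C\sqrt\eps,
\end{equation}
where $C$ does not depend on $\eps$ or on the number of cylinders.

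\subsection{The limit maps}
On each component of $\hat\Si^*_\infty$ we can choose constants $c_j$ so that $u_j-c_j$ converges weakly in $H^1_{loc}$ to a map $u$ of finite energy, where either $c_j=0$ or $|c_j|\to\infty$. In local computations we use conformal coordinates for $\hat\Si_j$ that converge smoothly to conformal coordinates for the limit. Let $\fm$ be the weak limit of the measures $|\dd(\tilde u_j-u)|^2$ on $\hat\Si^*_\infty$.

\begin{lemma}\label{lemma:defect}
We have $\dd u_j\to\dd u$ in $L^1_{loc}$, and $u$ is weakly conformal. The measure $\fm$ is concentrated on a countable set and has total mass at most $C\eps$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:defect}]
Locally $\tilde u_j$ is the sum of a harmonic map and the logarithmic potential of a bounded measure. Hence $\dd\tilde u_j$ is precompact in $L^1_{loc}$, which gives the first claim and $k(u)=0$. It also gives $|\dd(\tilde u_j-u)|\rightharpoonup0$ in $L^2_{loc}$. Therefore $|\dd u||\dd(\tilde u_j-u)|\to0$ in $L^1_{loc}$, and so $k(\tilde u_j-u)\to0$ in $L^1_{loc}$.

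We can thus apply \eqref{est:conformal} and Lemma \ref{lemma:area} to $\tilde u_j-u$. Since $|\Delta u|\le\nu$, we find that $\fm(D)\le C\nu(\overline{2D})^2$ for all small coordinate discs $D$.

Given $a>0$, remove the finitely many atoms of $\nu$ of mass greater than $a$. Any compact subset of what remains is covered by discs whose doubles have bounded overlap and $\nu$-measure at most $2a$. So what remains has $\fm$-measure at most $Ca$. Letting $a\to0$ shows that $\fm$ is concentrated on the atoms of $\nu$. The choice $a=\eps$ gives the mass bound, by \eqref{est:atoms}.
\end{proof}

\begin{lemma}\label{lemma:limit}
On each component of $\Si_\infty$, either $u$ is constant, or $c_j=0$ and $u$ is a free boundary minimal surface supported by $N$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:limit}]
Variations supported in the interior are admissible, so $u$ is harmonic in the interior, and the nodal points are removable because the energy is finite. In particular $u$ is constant on closed components.

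Consider a component with boundary and suppose first that $c_j=0$. Let $A(y)$ be either $P_y$ or $\chi(y)\mathrm{Id}$, where $\chi$ is smooth, vanishes near $N$ and is constant outside a compact set. For smooth $\varphi$ supported away from the nodal points, the variations $A(u_j)\varphi$ are admissible and bounded in norm. Hence
\[
\int\ip{\dd u_j}{A(u_j)\dd\varphi}+\int\ip{\dd u_j}{(DA(u_j)\dd u_j)\varphi}\to0.
\]
Passing to the limit, we see that $I(\varphi):=\int\ip{\dd u}{\dd(A(u)\varphi)}$ satisfies $|I(\varphi)|\le C\int|\varphi|\,\dd\fm$. So $I$ is a measure concentrated on a countable set. On the other hand $I(\varphi)\to0$ along bounded sequences that tend to zero in $H^1$. Logarithmic cut-off functions thus show that $I$ has no atoms, so $I=0$. They also allow us to drop the restriction on the support. This is the argument of \cite{Be,FMS} in the present setting, and it yields
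\begin{equation}\label{eq:limit}
\int\ip{\dd u}{\dd(A(u)\varphi)}=0\quad\text{for all smooth }\varphi.
\end{equation}
If $|c_j|\to\infty$, then $P_{u_j}\to\mathrm{Id}$ and $DP(u_j)\to0$ in measure. The same argument then gives \eqref{eq:limit} with $A=\mathrm{Id}$, so $u$ is constant.

It remains to show that a non-constant $u$ maps the boundary into $N$. We work on a half-disc $\{x_2>0\}$ away from the nodal points. The even extension of $u$ solves $-\Delta u=\mu$ for a measure $\mu\in H^{-1}$ supported on $\{x_2=0\}$. Such a measure does not charge sets of capacity zero, and $\int\ip{\dd u}{\dd v}=\int v\,\dd\mu$ for the quasi-continuous representative of any bounded $v\in H^1$ with compact support, see \cite{BB}. Thus \eqref{eq:limit} gives $\chi(u)\mu=0$ for all $\chi$ as above. So the Lebesgue density of $\mu$ vanishes almost everywhere on the set $Y$ of boundary points at which $u\notin N$.

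Now $\partial_2u$ is the sum of a multiple of the Poisson integral of $\mu$ and a harmonic map that is odd in $x_2$. By Fatou's theorem it has non-tangential limit zero almost everywhere on $Y$. By conformality the same is true for the holomorphic map $\partial_zu$. If $Y$ had positive length, the uniqueness theorem of Luzin and Privalov \cite{Koo} would force $\partial_zu\equiv0$.

Hence the trace of $u$ takes values in $N$, and \eqref{eq:limit} for $A=P$ says that it is weakly half-harmonic. Such maps are smooth by \cite{DR,DP}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:PS}]
By Lemma \ref{lemma:defect} and \eqref{est:necks} we have $|e-E(u;\Si_\infty)|\le C\sqrt\eps$, and Lemma \ref{lemma:limit} shows that $E(u;\Si_\infty)\in\cA_\gamma$. As $\eps$ is arbitrary and $\cA_\gamma$ is closed, $e\in\cA_\gamma$.

If $e>0$ and $\eps$ is small, then $u$ is a free boundary minimal surface on some component. Its image is not contained in $N$, since otherwise its normal derivative would be both tangent and orthogonal to $N$, and $u$ would be constant. So $G_\eta(u)>0$ on this component for small $\eta$, and the second claim follows from Fatou's lemma.
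\end{proof}

\section{Construction of the deformation}\label{sect:flow}
\begin{lemma}\label{lemma:pseudo}
Let $\cK\subset\cP(\Si)$ be a closed set on which $E>0$ and $\slope>\sigma>0$. Then there is a continuous flow on $\cP(\Si)$, defined for all $t\ge0$, with $\norm{\partial_tu}_g\le1$ and $|\partial_tg|_g\le1$, along which $\frac{\dd}{\dd t}E\le-\sigma$ on $\cK$. On each interval $[0,T]$ it has the properties (1) and (2) of Proposition \ref{prop:flow}.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:pseudo}]
By \eqref{eq:var}, for each point $(u,g)\in\cK$ we can choose $\varphi$, $\psi$ and a smooth symmetric tensor $h$ with compact support in the interior so that $\psi$ vanishes near $Z(u)$ and
\[
\norm{P_u\varphi+\psi}_g<1,\qquad\sup|h|_g<1,\qquad\dd E(u,g)[P_u\varphi+\psi,h]<-\sigma.
\]
With the same $(\varphi,\psi,h)$, these inequalities persist on a neighbourhood of $(u,g)$. We choose it so small that $E>0$ on it and that $d(u)$ has a positive lower bound on $\partial\Si\cap\operatorname{supp}\psi$, uniformly on this neighbourhood. On the complement of $\cK$ we use $(\varphi,\psi,h)=0$.

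A locally finite, locally Lipschitz partition of unity combines these choices into a locally Lipschitz vector field $(P_u\varphi+\psi,h)$ on $\cP(\Si)$. The bounds on the speed give $e^{-t}g\le g_t\le e^tg$. They also show that an orbit on a bounded time interval is Cauchy and converges in $\cP(\Si)$, so the flow exists for all $t\ge0$. A compact set meets the supports of only finitely many members of the partition, which gives (2).

Finally, let $x\in Z(u_{t_0})$. For $t$ near $t_0$, all the terms $\psi$ that enter the vector field vanish at $x$. So $u_t(x)$ follows a time dependent vector field of the form $y\mapsto P_y\varphi(t)$, which is tangent to $N$, and hence stays in $N$. The other claims of (1) are clear.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
We first claim that for some $\eta\in(0,1)$ we have $\slope>\eta$ on
\[
\cK_1=\{W/2\le E\le W+1,\ G_\eta\le\eta\}.
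\]
Otherwise there would be $\eta_j\to0$ and pairs with energy in $[W/2,W+1]$ for which both $\slope$ and $G_{\eta_j}$ are at most $\eta_j$. As $G_\eta\le G_{\eta_j}$ for $\eta_j\le\eta$, this contradicts the second part of Proposition \ref{prop:PS}.

We run the flow of Lemma \ref{lemma:pseudo} for $\cK_1$. While $E\le W+1$, the function $G_\eta$ changes at a rate of at most $C_1=C(W)/\eta$. We set $t_1=\eta/(2C_1)$ and consider $\beta<\min(\frac12,\de,\eta t_1/2)$. If $E\le W+\beta$ and $G_\eta\le\eta/2$ initially, then on $[0,t_1]$ the orbit stays in $\cK_1$ unless its energy drops below $W/2$. So every pair that satisfies \eqref{ass:start} has energy at most $W-\beta$ at time $t_1$.

By \eqref{ass:gap} and the first part of Proposition \ref{prop:PS}, there is $\sigma>0$ with $\slope>\sigma$ on $\cK_2=\{W-\de\le E\le W-\beta\}$. We continue with the flow for $\cK_2$ until time $T=t_1+\de/\sigma$, which gives (3). The last claim holds as the construction can be transported by diffeomorphisms.
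\end{proof}

\section{Analysis of perforated surfaces}\label{sect:holes}
Throughout this section $S$ is a closed oriented surface of genus $\gamma\ge0$, and we assume that \eqref{ass:gap} holds for some $0<2\de<W$.

\subsection{Teichm\"uller spaces}
We fix points $x_1,\dots,x_q\in S$, where $q=3,1,0$ for $\gamma=0$, $\gamma=1$ and $\gamma\ge2$ respectively. Let $\cD$ be the group of diffeomorphisms of $S$ that fix these points and are isotopic to the identity. We use the following standard facts, see \cite{EE,Hub}.

The group $\cD$ is contractible. There is a continuous family $g_\tau$ of unit area metrics of constant curvature, indexed by the Teichm\"uller space $\cT$ of $S$, so that each smooth metric $g$ is conformal to $\Phi_g^*g_{\tau(g)}$ for unique $\tau(g)\in\cT$ and $\Phi_g\in\cD$. These depend continuously on $g$ in the smooth topology. The set $\cT_\iota=\{\tau:\inj(g_\tau)\ge\iota\}$ is compact modulo the mapping class group.

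Now add further points $x_{q+1},\dots,x_b$. The configurations $(z_1,\dots,z_b)$ of distinct points with $z_i=x_i$ for $i\le q$ form a manifold whose universal cover we can identify with $\R^{2(b-q)}$. The map $\Phi\mapsto(\Phi(x_i))_i$ lifts to a fibration $\cD\to\R^{2(b-q)}$, which has a continuous section $\xi\mapsto\Psi_\xi$. We denote the image of $\Phi_g$ by $\xi(g)$. Then $(\tau(g),\xi(g))$ is the class of $g$ in the Teichm\"uller space $\cT\times\R^{2(b-q)}$ of the marked surface. On both Teichm\"uller spaces, closed balls for the Teichm\"uller distance are compact, and metrics with $e^{-T}g\le g'\le e^Tg$ have distance at most $T$.

We fix $\iota>0$. If $\gamma=0$, then $\cT$ is a point and we take $\iota$ so that $\cT_\iota=\cT$. In this section $C$ only depends on $N$, $\gamma$, $\iota$ and $W$.

\begin{lemma}\label{lemma:section}
For every small $\rho>0$ there is an integer $3\le b\le C\rho^{-2}$ with the following property. For each compact $K\subset\cT$ there is a continuous map $\xi^*\colon\cT\to\R^{2(b-q)}$ so that the points of the configuration $\xi^*(\tau)$ are $\rho$-dense in $(S,g_\tau)$ for all $\tau\in K\cap\cT_\iota$.
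\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:section}]
There is $b_0\le C\rho^{-2}$ so that each $g_\tau$, $\tau\in\cT_\iota$, has a $\rho/4$-dense set of $b_0$ points. We use $\dim\cT+1$ groups of $b_0$ points each, in addition to $x_1,\dots,x_q$.

Given $K$, we choose $b-q$ disjoint embedded arcs that avoid $x_1,\dots,x_q$ and are $\rho/4$-dense for every $\tau\in K$, for instance parallel copies of one long arc. Each point will move on its own arc, so no collisions occur.

By dimension theory we can cover $K\cap\cT_\iota$ by $\dim\cT+1$ finite families, each consisting of disjoint closed sets, where the sets are so small that on each of them the distance functions of the $g_\tau$ agree up to a factor of $2$. Over each set of the $i$-th family we place the points of the $i$-th group on their arcs so that they are $\rho/2$-dense for one of these metrics, and hence $\rho$-dense for all of them. Tietze's theorem extends these choices to a continuous map from $\cT$ into the product of the arcs. This product is a cube, so the map lifts to the universal cover.
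\end{proof}

\subsection{The family of perforations}\label{subsec:family}
We fix a small $\rho>0$, set $r=\rho^3$ and take $b$ from Lemma \ref{lemma:section}. We then let $\eta,\beta,T$ be as in Proposition \ref{prop:flow} for surfaces of genus $\gamma$ with $b$ boundary components. Given $\tau_0\in\cT$, let $K$ be the closed ball of radius $T$ around $\tau_0$, and let $\xi^*$ be as in Lemma \ref{lemma:section}. We choose $L$ so large that all $(\tau_0,\xi)$ with $|\xi|\ge L$ have distance greater than $T$ from the compact set $\{(\tau,\xi^*(\tau)):\tau\in K\}$.

Let $\cQ$ be the set of $e^T$-quasiconformal maps $Q\colon(S,g_{\tau_0})\to(S,g_\tau)$, $\tau\in K$, with $Q\in\cD$. These maps and their inverses are equicontinuous. They are also uniformly absolutely continuous with respect to area, see \cite{AIM}.

By equicontinuity we can choose disjoint smooth closed discs $D_1,\dots,D_b$, with $x_i$ in the interior of $D_i$, that are so dense in $S$ that
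\[
\diam Q\Psi_\xi(D_i)>r\quad\text{for all }Q\in\cQ\text{ and }|\xi|\le L.
\]
Thin neighbourhoods of long disjoint arcs will do. Shrinking $D_i$ towards $x_i$ inside disjoint neighbourhoods, we get a smooth family of diffeomorphisms $\Lambda_s$, $s\in[0,1]^b$, that fix all $x_i$ and start from $\Lambda_{(1,\dots,1)}=\mathrm{id}$. We can arrange that $\Lambda_s(D_i)=D_i$ if $s_i=1$, and that $\diam Q\Psi_\xi\Lambda_s(D_i)<r$ for all $Q,\xi$ as above if $s_i=0$. We set
\[
\Si=S\setminus\bigcup_i\operatorname{int}D_i,\qquad B=\{|\xi|\le L\}\times[0,1]^b.
\]

Now let $M$ be a compact manifold and let $p\mapsto U_p\in C^0\cap H^1(S;\R^n)$ be a continuous family on $M$ with the following two properties.
\begin{itemize}
\item[(H1)] Each $(U_p,g_{\tau_0})$ satisfies \eqref{ass:start} on $S$.
\item[(H2)] For each $p$ there is $\theta_p\in C^0\cap H^1(S;[0,1])$ which equals $1$ wherever $U_p\notin N$ and satisfies $\norm{\theta_p\circ Q^{-1}}_{W^{1,1}(S,g_\tau)}\le r$ for all $Q\in\cQ$.
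\end{itemize}
For $y=(p,\xi,s)\in M\times B$ we restrict the pair
\[
(u_y,g_y)=\big(U_p\circ\Psi_\xi\Lambda_s,\ (\Psi_\xi\Lambda_s)^*g_{\tau_0}\big)
\]
to $\Si$. The restriction again satisfies \eqref{ass:start}, and we let $(u_{y,t},g_{y,t})$ be its deformation. By part (2) of Proposition \ref{prop:flow}, extending $g_{y,t}$ by $g_y$ gives a continuous family of smooth metrics on $S$. We write
\begin{gather*}
\tau=\tau(g_{y,t})\in K,\qquad\Phi=\Phi_{g_{y,t}},\qquad Q=\Phi(\Psi_\xi\Lambda_s)^{-1}\in\cQ,\\
z_i=\Phi(x_i),\qquad H_i=\Phi(D_i),\qquad\Omega=\Phi(\Si),\qquad v=u_{y,t}\circ\Phi^{-1}\colon\Omega\to\R^n.
\end{gather*}
So $v$ is the deformed map, viewed on the surface $(S,g_\tau)$ with the holes $H_i$ removed. Finally we define
\[
\Theta(y,t)=\big(\xi(g_{y,t})-\xi^*(\tau),\ \diam H_1-r,\dots,\diam H_b-r\big)\in\R^{\dim B}.
\]

\begin{lemma}\label{lemma:degree}
The map $\Theta$ has no zeros on $M\times\partial B\times[0,T]$. On $M\times\partial B$, each $\Theta(\cdot,t)$ is homotopic through maps without zeros to $(\xi-\xi^*(\tau_0),s_1-\frac12,\dots,s_b-\frac12)$, which has degree one on $B$.
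\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:degree}]
The class of $g_y$ is $(\tau_0,\xi)$, and the class of $g_{y,t}$ is within distance $T$ of it. So the first component of $\Theta$ does not vanish if $|\xi|=L$. Since $H_i=Q\Psi_\xi\Lambda_s(D_i)$, the component $\diam H_i-r$ is negative for $s_i=0$ and positive for $s_i=1$. To obtain the homotopy we first let $t$ decrease to $0$, where the first component is $\xi-\xi^*(\tau_0)$, and then interpolate linearly in the other components. Note that $|\xi^*(\tau_0)|<L$.
\end{proof}

\subsection{Filling in the holes}
We call $(y,t)$ \emph{good} if $\tau\in\cT_\iota$, every point of $(S,g_\tau)$ has distance less than $2\rho$ from some $z_i$, and $r/2<\diam H_i<2r$ for all $i$. Every zero of $\Theta$ with $\tau\in\cT_\iota$ is good. The next lemma is a quantitative version of the fact that a Dirichlet condition on many tiny holes acts on the whole surface, compare \cite{CM}.

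\begin{lemma}\label{lemma:fill}
To each good $(y,t)$ we can continuously assign a map $V\in H^1(S;\R^n)$ with $|V|\le R$ so that
\[
E(V,g_\tau)\le E(u_{y,t},g_{y,t})+C\sqrt\rho,\qquad\int_Sd(V)^2\le C\sqrt\rho.
\]
If $U_p$ is a constant in $N$, then $V=U_p$. If $t=0$ and $U_p$ maps into $N$, then $\norm{V-U_p}_{L^1}\le C\sqrt\rho$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:fill}]
We compose $v$ with the nearest point projection onto $\overline{B_R(0)}$, which fixes $N$ and does not increase the energy, and keep the name $v$. Let $\chi=\prod_i\zeta(\dist(\cdot,z_i)/2r)$. This function vanishes near all holes and satisfies
\[
\int_S|\dd\chi|+|\{\chi<1\}|\le Cbr\le C\rho.
\]
With $\bar v=\int\chi v/\int\chi$ we define
\[
\tilde v=\bar v+\chi(v-\bar v),\qquad V=e^{\rho\Delta}\tilde v,
\]
where $\Delta$ is the Laplacian of $g_\tau$. Then $|V|\le R$, and $V$ depends continuously on $(y,t)$. We use the standard estimates
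\[
\norm{\dd e^{\rho\Delta}\varphi}_{L^\infty}\le C\rho^{-1/2}\norm\varphi_{L^\infty},\qquad\norm{e^{\rho\Delta}\varphi-\varphi}_{L^1}\le C\rho^{1/2}\norm{\dd\varphi}_{L^1},
\]
which hold uniformly for $\tau\in\cT_\iota$. Since $\dd\tilde v=\chi\,\dd v+(v-\bar v)\dd\chi$, they give
\[
\norm{\dd V}_{L^2}^2=\int\ip{\dd\tilde v}{\dd e^{\rho\Delta}V}\le\norm{\dd v}_{L^2(\Omega)}\norm{\dd V}_{L^2}+C\sqrt\rho,
\]
which implies the energy bound. They also give $\norm{V-v}_{L^1(\Omega)}\le C\sqrt\rho$. As $|S\setminus\Omega|\le C\rho$, and as $v=U_p$ on $\Omega$ in the two special cases, it only remains to show that $\int_\Omega d(v)\le C\sqrt\rho$.

Let $\theta=\theta_p\circ Q^{-1}$ and $w=\min(d(v),1)(1-\theta)$. If $\theta<1$ at a point of $\partial\Omega$, then the corresponding point of $\partial\Si$ lies in $Z(u_y)\subset Z(u_{y,t})$. So $w$ vanishes on $\partial\Omega$ and extends by zero to a function in $C^0\cap H^1(S)$. It satisfies $|\dd w|\le|\dd v|+|\dd\theta|$, where we set $\dd v=0$ in the holes.

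Let $\bar w(\sigma)$ be the mean of $w$ on $\partial B_\sigma(z_i)$. For $\sigma\le r/4$ this circle meets $H_i$, so $\bar w(\sigma)\le\int_{\partial B_\sigma}|\dd w|$. For all $\sigma\le3\rho$ we have $|\bar w'(\sigma)|\le C\sigma^{-1}\int_{\partial B_\sigma}|\dd w|$. Averaging the first bound over $[r/8,r/4]$ and integrating the second, we get for $r/8\le\sigma\le3\rho$ that
\[
\bar w(\sigma)\le C\int_{B_{3\rho}(z_i)}\frac{|\dd w|}{\max(r,\dist(\cdot,z_i))}\le C|\log\rho|^{\frac12}\norm{\dd v}_{L^2(B_{3\rho}(z_i))}+\frac Cr\norm{\dd\theta}_{L^1(B_{3\rho}(z_i))}.
\]
We now select a maximal $\rho$-separated subset of the $z_i$. The corresponding balls $B_{3\rho}(z_i)$ cover $S$ with bounded overlap, and there are at most $C\rho^{-2}$ of them. Summing over these balls and using (H2) yields
\[
\int_Sw\le C\rho^{-2}r^2+C\rho|\log\rho|^{\frac12}\norm{\dd v}_{L^2}+C\rho^2\le C\sqrt\rho.
\]
Since $d(v)\le2R(w+\theta)$ on $\Omega$ and $\int\theta\le r$, this completes the proof.
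\end{proof}

\section{Proofs of the main results}\label{sect:proofs}
\subsection{Spherical classes}
Let $f$ be as in Theorem \ref{thm:1}, let $\alpha=f_*[S^m]$, and let $S=S^2$ carry the round metric of unit area. A \emph{filling} is a continuous map $p\mapsto V_p\in H^1(S;\R^n)$ on a compact oriented $(m+1)$-manifold $M$ so that $V_p$ is a constant in $N$ for $p\in\partial M$, and so that the resulting map $\partial M\to N$ represents $\alpha$. We call it an \emph{$\eps$-filling} if in addition $|V_p|\le R$ and $\int_Sd(V_p)^2\le\eps$ for all $p$. We define
\[
W(\eps)=\inf_{\eps\text{-fillings}}\ \max_{p\in M}E(V_p),\qquad W=\sup_{\eps>0}W(\eps)=\lim_{\eps\downarrow0}W(\eps).
\]

\begin{lemma}\label{lemma:width}
We have $0<W\le4\pi\Lip(f)^2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:width}]
By Poincar\'e's inequality the mean values of an $\eps$-filling satisfy $d(\bar V_p)^2\le CE(V_p)+2\eps$. If $\eps$ and all energies were small, projecting $\bar V_p$ to $N$ would extend the map $\partial M\to N$ to $M$. This is impossible as $\alpha\ne0$, so $W>0$.

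For the upper bound we view $S^2$ as an equator of the unit sphere $S^m$. For $p$ in the open unit ball of $\R^{m+1}$ we set
\[
V_p(x)=f\Big(p+\frac{1-|p|^2}{|x+p|^2}(x+p)\Big),\qquad x\in S^2.
\]
The inner map is conformal onto a round $2$-sphere in $S^m$, so $E(V_p)\le4\pi\Lip(f)^2$. The family extends continuously in $L^2$ to the closed ball, with $V_p\equiv f(p)$ for $|p|=1$. So for every $\eps$ the maps $e^{t\Delta}V_p$ form an $\eps$-filling with the same energy bound if $t>0$ is small.
\end{proof}

\begin{lemma}\label{lemma:prepare}
Let $\eta>0$. For every sufficiently small $\beta>0$ there is $C_\beta$ so that the following holds. For each $a>0$ there is a filling $U_p$, continuous in $C^0\cap H^1$, whose members satisfy \eqref{ass:start}. Moreover, there are $\theta_p\in C^0\cap H^1(S;[0,1])$ which equal $1$ wherever $U_p\notin N$ and satisfy $\norm{\dd\theta_p}_{L^2}\le C_\beta$ and $|\{\theta_p>0\}|\le a$.
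\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:prepare}]
For small $\kappa>0$ there is a smooth map $\Pi\colon\R^n\to\R^n$ which fixes $N$, maps $\{d\le\kappa\}$ onto $N$, does not increase $d$, and has $\Lip(\Pi)\le1+C\kappa$. Indeed, in a fixed tubular neighbourhood $\{d<d_0\}$ we can change the length of normal vectors by a smooth function $\lambda$ with $\lambda=0$ on $[0,\kappa]$, $\lambda(d)=d$ near $d_0$, $d-2\kappa\le\lambda(d)\le d$ and $0\le\lambda'\le1+C\kappa$. We fix $\kappa=\kappa(\beta)$ so that $\Pi$ increases energies below $W+1$ by at most $\beta/2$.

For small $t>0$ we take a $t^2$-filling $V_p$ with energies at most $W+\beta/2$ and set
\[
V_p'=e^{t\Delta}V_p,\qquad U_p=\Pi\circ V_p',\qquad\theta_p=\min\big(1,(2d(V'_p)/\kappa-1)_+\big).
\]
Then $U_p$ is a filling with energies at most $W+\beta$, we have $\theta_p=1$ where $U_p\notin N$, and $\norm{\dd\theta_p}_{L^2}\le C/\kappa$. Expanding in eigenfunctions and using $(1-e^{-x})^2\le x(1-e^{-2x})$, we get $\norm{V_p'-V_p}_{L^2}^2\le2t(E(V_p)-E(V_p'))$. Hence
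\begin{equation}\label{est:heat}
\int_Sd(V_p')^2\le4t\big(E(V_p)-E(V_p')\big)+2t^2.
\end{equation}
In particular $|\{\theta_p>0\}|\le Ct/\kappa^2\le a$ for small $t$.

Finally suppose that $E(U_p)>W-\beta$. Then $E(V_p)-E(V_p')\le2\beta$. Since $|\dd V_p'|^2\le C/t$, we obtain from \eqref{est:heat} that
\[
G_\eta(U_p)\le\frac Ct\,|\{d(V_p')>\eta\}|\le C\eta^{-2}(\beta+t).
\]
This is at most $\eta/2$ if $\beta$ and $t$ are small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Suppose that \eqref{ass:gap} holds for $\gamma=0$ and some $0<2\de<W$. We fix a small $\rho$ and carry out the construction of Section \ref{subsec:family}, with $\beta$ so small that Lemma \ref{lemma:prepare} applies. This determines $T$ and $\cQ$. For $Q\in\cQ$ we have
\[
\norm{\theta_p\circ Q^{-1}}_{W^{1,1}}\le|Q(\{\theta_p>0\})|+e^{T/2}C_\beta|Q(\{\theta_p>0\})|^{\frac12}.
\]
As the maps in $\cQ$ are uniformly absolutely continuous, a small enough choice of $a$ in Lemma \ref{lemma:prepare} gives a filling $U_p$, $p\in M$, which satisfies (H1) and (H2).

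The good points form an open neighbourhood of the zero set of $\Theta$. We approximate $\Theta(\cdot,T)$ uniformly by a smooth map for which $0$ is a regular value, both on $M\times B$ and on $\partial M\times B$. If the approximation is close enough, its zero set $M'$ consists of good points and avoids $M\times\partial B$. So $M'$ is a compact oriented $(m+1)$-manifold with boundary $M'\cap(\partial M\times B)$. By Lemma \ref{lemma:degree}, this boundary is oriented bordant to $\partial M\times\{\mathrm{pt}\}$ in $\partial M\times B$.

Lemma \ref{lemma:fill} now provides a continuous family of maps $V$ on $M'$. At a point $(p,\xi,s)\in\partial M'$ the map $V$ is the constant $U_p$, so the boundary values represent $\alpha$. We have thus found a $C\sqrt\rho$-filling. By part (3) of Proposition \ref{prop:flow} its energies are at most $W-\de+C\sqrt\rho$, and so
\[
W(C\sqrt\rho)\le W-\de+C\sqrt\rho.
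\]
Neither $C$ nor $\de$ depends on $\rho$. Letting $\rho\to0$ gives the contradiction $W\le W-\de$.
\end{proof}

\subsection{Incompressible surfaces}
We recall from \cite{SY,Wh} that each map in $H^1(S;N)$ induces a conjugacy class of homomorphisms $\pi_1(S)\to\pi_1(N)$, and that this class is eventually constant along weakly convergent sequences. We simply refer to it as the \emph{class} of the map. Smooth maps are dense in $H^1(S;N)$ by \cite{SU}, so all maps in the class of $f$ have energy at least $W$.

\begin{proof}[Proof of Theorem \ref{thm:2}]
Non-contractible loops in $N$ have length bounded away from zero. So the energy of a map in the class of $f$ is at least a fixed multiple of the modulus of any essential annulus in $S$. Every $(S,g_\tau)$ contains such an annulus with modulus bounded from below, and the largest modulus tends to infinity as $\inj(g_\tau)\to0$. Hence $W>0$, and we can fix $\iota>0$ so that
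\begin{equation}\label{est:thick}
\tau\in\cT_{2\iota}\quad\text{whenever }E(V,g_\tau)\le W+2\text{ for some }V\text{ in the class of }f.
\end{equation}

Suppose that \eqref{ass:gap} holds for some $0<2\de<\min(W,1)$. Rellich's theorem and the compactness of $\cT_\iota$ modulo the mapping class group give numbers $a,\eps>0$ so that the following holds for all $\tau\in\cT_\iota$.
\begin{itemize}
\item[(a)] Two maps in $H^1(S;N)$ with $g_\tau$-energy at most $W+2$ and $L^1$-distance at most $3a$ have the same class.
\item[(b)] If $V\in H^1(S;\R^n)$ satisfies $|V|\le R$, $E(V,g_\tau)\le W+1$ and $\int d(V)^2\le\eps$, then there is $V'\in H^1(S;N)$ with $\norm{V-V'}_{L^1}<a$ and $E(V',g_\tau)\le E(V,g_\tau)+\de/2$.
\end{itemize}
For $V$ as in (b) we define the class of $(V,\tau)$ to be that of $V'$. By (a) it is well defined and locally constant.

We fix $\rho$ so small that $C\sqrt\rho<\min(a,\eps,\de/2)$, for $C$ as in Lemma \ref{lemma:fill}. This determines $b$, $\eta$, $\beta$ and $T$. We then choose $\tau_0$ and a smooth map $U\colon S\to N$ in the class of $f$ with $E(U,g_{\tau_0})\le W+\beta$. The construction of Section \ref{subsec:family} applies with $M$ a point, since $G_\eta(U)=0$ and we can take $\theta=0$.

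By Lemma \ref{lemma:degree} and the Leray--Schauder continuation theorem, the zero set of $\Theta$ contains a compact connected set $\Gamma$ that meets both $\{t=0\}$ and $\{t=T\}$. At the points of $\Gamma$ with $\tau\in\cT_\iota$, Lemma \ref{lemma:fill} gives a map $V$ to which (b) applies. Let $\Gamma_0$ be the set of those points at which $(V,\tau)$ has the class of $f$.

The set $\Gamma_0$ is closed, and it is open in $\Gamma$ by \eqref{est:thick}. It contains the points with $t=0$, because there $\tau=\tau_0\in\cT_{2\iota}$ and $\norm{V-U}_{L^1}<a$. Hence $\Gamma_0=\Gamma$. At a point with $t=T$ we thus obtain a map $V'\in H^1(S;N)$ in the class of $f$ with
\[
E(V',g_\tau)\le W-\de+C\sqrt\rho+\de/2<W,
\]
which contradicts the definition of $W$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1}]
If $H_2(N;\Z)\neq0$, take a map from a closed connected oriented surface of least genus that is non-trivial in homology. If this genus is zero, Theorem \ref{thm:1} applies. Otherwise the map is incompressible, since compressing would reduce the genus, and Theorem \ref{thm:2} applies.

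This covers orientable surfaces. For non-orientable surfaces other than $\R P^2$, the orientation cover is incompressible. By geometrisation, a closed orientable prime $3$-manifold is $S^1\times S^2$, is covered by $S^3$, has a subgroup $\Z^2$ in its fundamental group, or is hyperbolic. Theorem \ref{thm:1} applies in the first two cases. Theorem \ref{thm:2} applies in the other two, where we use \cite{KM} in the hyperbolic case.
\end{proof}

\appendix
\section{Area estimates}
The Dirichlet energy of a map is not controlled by the total mass of its Laplacian, but its area is. This is a dual form of Wente's inequality \cite{We}. We prove the two versions used in Section \ref{sect:PS}, writing $J(u)=|\partial_1u\wedge\partial_2u|$ as before.

\begin{lemma}\label{lemma:area}
Let $u\in H^1(D_2;\R^n)$ be a map on the disc of radius $2$ so that $\Delta u$ is a measure of total mass $a$. Then
\[
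\int_{D_1}J(u)\le C\big(a+\norm{\partial_2u}_{L^1(D_2)}\big)\big(a+\norm{\nabla u}_{L^1(D_2)}\big).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:area}]
Let $\mu=\Delta u$ and $\Gamma_x(z)=\frac1{2\pi}\log|z-x|$, and write $u=w+h$ with $w=\int\Gamma_x\,\dd\mu(x)$ and $h$ harmonic. By antisymmetry, for almost every $z$,
\[
\partial_1w\wedge\partial_2w=\frac12\iint\det(\nabla\Gamma_x,\nabla\Gamma_{x'})\,\dd\mu(x)\wedge\dd\mu(x').
\]
The determinant vanishes for $x=x'$. For $x\ne x'$, its $L^1(\R^2)$-norm is invariant under similarities and so equals
\[
\frac1{4\pi^2}\int_{\R^2}\frac{|\operatorname{Im}z|}{|z|^2|z-1|^2}<\infty.
\]
Hence $\int J(w)\le Ca^2$. We also have $\norm{\nabla w}_{L^1(D_2)}\le Ca$, and therefore $\sup_{D_1}|\partial_ih|\le C(a+\norm{\partial_iu}_{L^1(D_2)})$. The claim follows from $J(u)\le J(w)+2|\nabla w||\nabla h|+|\partial_1h||\partial_2h|$.
\end{proof}

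\begin{lemma}\label{lemma:neck}
Let $u\in H^1([0,L]\times S^1;\R^n)$, $L\in\mathbb N$, be so that $\Delta u$ is a finite measure. Let $a_i$ be its mass on $Q_i=[i,i+1]\times S^1$, and set $A=(\sum a_i^2)^{1/2}$ and $\Lambda=\norm{\nabla u}_{L^2}+\sum a_i$. Then for $10\le\ell\le L/2$,
\[
\int_{[\ell,L-\ell]\times S^1}J(u)\le C\big(A+\Lambda e^{-\ell}\big)\big(A+\norm{\nabla u}_{L^2}\big).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:neck}]
The fundamental solution $\Gamma(s,\vartheta)=\frac1{4\pi}\log(\cosh s-\cos\vartheta)$ of the Laplacian on $\R\times S^1$ satisfies $\norm{\partial_\vartheta\Gamma}_{L^1(Q_i)}\le Ce^{-|i|}$. Write $u=\Gamma*\Delta u+h$. Then $\partial_\vartheta h$ is harmonic, has mean zero on each circle, and has $L^1$-norm at most $C\Lambda$ on each $Q_i$. So it decays exponentially away from the ends of the cylinder, and
\[
\norm{\partial_\vartheta u}_{L^1(Q_i)}\le C\sum_{i'}e^{-|i-i'|}a_{i'}+C\Lambda\big(e^{-i}+e^{-(L-i)}\big).
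\]
We cover each $Q_i$ by a bounded number of unit discs, apply Lemma \ref{lemma:area} with $\partial_2=\partial_\vartheta$, and sum over $i$ with the Cauchy--Schwarz inequality.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.
\bibitem{Be} F. Bethuel, Weak limits of Palais--Smale sequences for a class of critical functionals, \emph{Calc. Var. Partial Differential Equations} 1 (1993).
\bibitem{BB} H. Brezis and F. Browder, A property of Sobolev spaces, \emph{Comm. Partial Differential Equations} 4 (1979).
\bibitem{CM} D. Cioranescu and F. Murat, Un terme \'etrange venu d'ailleurs, in \emph{Coll\`ege de France Seminar, Vol. II}, Pitman, 1982.
\bibitem{Co} R. Courant, \emph{Dirichlet's principle, conformal mapping, and minimal surfaces}, Interscience, 1950.
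\bibitem{DP} F. Da Lio and A. Pigati, Free boundary minimal surfaces: a nonlocal approach, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 20 (2020).
\bibitem{DR} F. Da Lio and T. Rivi\`ere, Sub-criticality of non-local Schr\"odinger systems with antisymmetric potentials and applications to half-harmonic maps, \emph{Adv. Math.} 227 (2011).
\bibitem{EE} C. Earle and J. Eells, A fibre bundle description of Teichm\"uller theory, \emph{J. Differential Geom.} 3 (1969).
\bibitem{Fr} A. Fraser, On the free boundary variational problem for minimal disks, \emph{Comm. Pure Appl. Math.} 53 (2000).
\bibitem{FS} A. Fraser and R. Schoen, Sharp eigenvalue bounds and minimal surfaces in the ball, \emph{Invent. Math.} 203 (2016).
\bibitem{FMS} A. Freire, S. M\"uller and M. Struwe, Weak convergence of wave maps from $(1+2)$-dimensional Minkowski space to Riemannian manifolds, \emph{Invent. Math.} 130 (1997).
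\bibitem{GL} A. Girouard and J. Lagac\'e, Large Steklov eigenvalues via homogenisation on manifolds, \emph{Invent. Math.} 226 (2021).
\bibitem{GJ} M. Gr\"uter and J. Jost, On embedded minimal disks in convex bodies, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 3 (1986).
\bibitem{Hub} J. Hubbard, \emph{Teichm\"uller theory and applications to geometry, topology, and dynamics, Vol. 1}, Matrix Editions, 2006.
\bibitem{Hum} C. Hummel, \emph{Gromov's compactness theorem for pseudo-holomorphic curves}, Birkh\"auser, 1997.
\bibitem{KM} J. Kahn and V. Markovic, Immersing almost geodesic surfaces in a closed hyperbolic three manifold, \emph{Ann. of Math.} 175 (2012).
\bibitem{KKMS} M. Karpukhin, R. Kusner, P. McGrath and D. Stern, Embedded minimal surfaces in $\mathbb S^3$ and $\mathbb B^3$ via equivariant eigenvalue optimization, arXiv:2402.13121.
\bibitem{KS1} M. Karpukhin and D. Stern, Min-max harmonic maps and a new characterization of conformal eigenvalues, \emph{J. Eur. Math. Soc.} 26 (2024).
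\bibitem{KS2} M. Karpukhin and D. Stern, From Steklov to Laplace: free boundary minimal surfaces with many boundary components, \emph{Duke Math. J.} 173 (2024).
\bibitem{Ko} G. Kokarev, Variational aspects of Laplace eigenvalues on Riemannian surfaces, \emph{Adv. Math.} 258 (2014).
\bibitem{Koo} P. Koosis, \emph{Introduction to $H_p$ spaces}, second edition, Cambridge University Press, 1998.
\bibitem{LP} P. Laurain and R. Petrides, Existence of min-max free boundary disks realizing the width of a manifold, \emph{Adv. Math.} 352 (2019).
\bibitem{LSZ} L. Lin, A. Sun and X. Zhou, Min-max minimal disks with free boundary in Riemannian manifolds, \emph{Geom. Topol.} 24 (2020).
\bibitem{MNS} D. Maximo, I. Nunes and G. Smith, Free boundary minimal annuli in convex three-manifolds, \emph{J. Differential Geom.} 106 (2017).
\bibitem{Pa} T. Parker, Bubble tree convergence for harmonic maps, \emph{J. Differential Geom.} 44 (1996).
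\bibitem{Pe} R. Petrides, Shape optimization for combinations of Steklov eigenvalues on Riemannian surfaces, \emph{Math. Z.} 307 (2024).
\bibitem{Pi} A. Pigati, The viscosity method for min-max free boundary minimal surfaces, \emph{Arch. Ration. Mech. Anal.} 244 (2022).
\bibitem{RSW} M. Rupflin, M. Struwe and C. Wright, Flowing to free boundary minimal surfaces, arXiv:2605.19574.
\bibitem{SSWZ} L. Sarnataro, D. Stryker, Z. Wang and X. Zhou, Existence of free boundary minimal disks in convex regions, arXiv:2606.02396.
\bibitem{SU} R. Schoen and K. Uhlenbeck, Boundary regularity and the Dirichlet problem for harmonic maps, \emph{J. Differential Geom.} 18 (1983).
\bibitem{SY} R. Schoen and S.-T. Yau, Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature, \emph{Ann. of Math.} 110 (1979).
\bibitem{St1} M. Struwe, On a free boundary problem for minimal surfaces, \emph{Invent. Math.} 75 (1984).
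\bibitem{St2} M. Struwe, Plateau flow or the heat flow for half-harmonic maps, \emph{Anal. PDE} 17 (2024).
\bibitem{Wa} Z. Wang, Existence of infinitely many free boundary minimal hypersurfaces, \emph{J. Differential Geom.} 126 (2024).
\bibitem{We} H. Wente, An existence theorem for surfaces of constant mean curvature, \emph{J. Math. Anal. Appl.} 26 (1969).
\bibitem{Wh} B. White, Homotopy classes in Sobolev spaces and the existence of energy minimizing maps, \emph{Acta Math.} 160 (1988).
\end{thebibliography}

\end{document}
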